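\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\F}{\mathscr F}

\begin{document}

\noindent{\LARGE\bf The sharp phase transition of Fisher--KPP}

\smallskip
\noindent{\LARGE\bf equations in Gaussian random environments}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textit{Abstract.} We study reaction-diffusion equations of Fisher--KPP type on the whole space with linear multiplicative noise. The noise is space-time white in dimension one, or white in time and smooth in space in any dimension. Let $\lambda$ be the Lyapunov exponent of the linearized equation. All solutions die out locally when $\lambda\le0$, the critical case included. When $\lambda>0$, all nonzero solutions synchronize with one strictly positive stationary solution. This determines the invariant laws for all values of the parameters. The transition is continuous. For white noise the threshold is explicit, and we prove the predicted exponents of the logarithm of the density: its mean is of order $-t^{1/3}$ at the critical point and of order $-\lambda^{-1/2}$ in the nearly critical stationary state. The proofs treat the solution map as a random cumulant semigroup.

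\section{Introduction}

Reaction-diffusion equations with multiplicative noise describe populations whose growth rate fluctuates in time and space. A strong noise can destroy a population that would thrive in a constant environment. This transition was studied in physics by Grinstein et al.\ (1996) and Tu et al.\ (1997); see also Zimmermann et al.\ (2000). The basic model is
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+au-\phi(u)+\sigma u\,\xi,\qquad t>0,\ x\in\R^d,
\end{equation}
where $u\ge0$, $a\in\R$, $\sigma>0$, and the product is in the It\^o sense.

Let $W$ be a space-time white noise on $\R\times\R^d$. The environment is the spatial convolution $\xi=\rho*W$, in one of two cases:
\begin{itemize}
\item[(W)] $d=1$ and $\rho=\delta_0$, so that $\xi$ is white;
\item[(S)] $d\ge1$ and $\rho$ is smooth with compact support.
\end{itemize}
We assume $\phi(z)=zg(z)$, where $g(0)=0$, $g$ is strictly positive and continuously differentiable on $(0,\infty)$, and
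\begin{equation}\label{g}
\alpha\le zg'(z)/g(z)\le\beta,\qquad z>0,
\end{equation}
for some constants $0<\alpha\le\beta<\infty$. The choices $\phi(z)=z^2$ and $\phi(z)=z^3$ give the Fisher--KPP and Allen--Cahn equations.

Formally, $\log u$ solves the KPZ equation with an upper wall. This leads to the following predictions in the physics literature. There is a single critical point, at which the free interface has velocity zero. The density vanishes continuously there, with an exponent not less than one. In dimension one, the logarithm of the critical density decreases like $-t^{1/3}$, and at distance $\lambda$ from the critical point this behavior lasts for a time of order $\lambda^{-3/2}$.

For white noise on the circle, Khoshnevisan et al.\ (2023) proved that there is a unique invariant law on strictly positive functions when the noise is sufficiently weak, and none when it is sufficiently strong. F\"oldes and Stacy (2026) developed persistence criteria in terms of Lyapunov exponents and applied them to the equation on the circle. Those authors allow nonlinear noise coefficients, which we do not, but their domain is compact. As far as we know, the sharpness of the transition on the whole space, the behavior at the critical point and the uniqueness of the positive invariant law have remained open.

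The problem is related to branching. For $\phi(z)=cz^2$, equation (\ref{spde}) is the conditional log-Laplace equation of a superprocess in a random environment; see Mytnik (1996) and Mytnik and Xiong (2007). Chen et al.\ (2026) and Hong et al.\ (2026) studied the persistence of that process for $a=0$, which is a question about the total mass of integrable solutions. For discrete branching random walks in space-time random environments, Comets and Yoshida (2011) expressed the survival criterion through the polymer free energy. Garet and Marchand (2013) proved extinction in the critical case by a block construction. These two works are the discrete counterparts of our threshold. They rely on a branching particle system, while $z^3$, for example, is not a branching mechanism.

Our approach comes from the work of He, Li and Xu (2016) on continuous-state branching processes in L\'evy environments. They freeze the environment and absorb the noise into the linear propagator, so that the stochastic equation for the cumulant becomes an integral equation solved path by path. They describe extinction by the solution with infinite data, and obtain the stationary law by running a two-sided environment back to $-\infty$. We carry out this scheme with the Green function of the stochastic heat equation in place of the exponential of a L\'evy process.

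The aim of this paper is to prove the above predictions. In Section~2, we construct the random semigroup of (\ref{spde}), the maximal solution $U_{0,t}$ and the maximal stationary solution $\bar u$. In Section~3, we discuss the Lyapunov exponent $\lambda$, which equals $a-\sigma^4/24$ in case (W). In Section~4, we prove extinction for $\lambda\le0$ and the bound $\E[g(\bar u(0,0))]\le\lambda$ for $\lambda\ge0$. In Section~5, we show that for $\lambda>0$ the field $\bar u$ is strictly positive and attracts every nonzero solution, and we classify the invariant laws. In Section~6, we prove for white noise and convex $g$ that
\[
-\E[\log U_{0,t}(0)]\asymp\tau^{1/3},\qquad c\tau^{-4/3}\le\E[g(U_{0,t}(0))]\le C\tau^{-2/3}
\]
whenever $\lambda\ge0$ and $\tau=t\wedge\lambda^{-3/2}$ is large. The first estimate does not need convexity. We do not determine the exact exponent in the second one.

\section{Random cumulant semigroups}

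In this section we solve (\ref{spde}) for a fixed environment. Throughout the paper, $c$ and $C$ are strictly positive constants that may change from line to line. They may depend on $d,\rho,\sigma,g$ and on an upper bound for $|a|$. We write $x_\pm=(\pm x)\vee0$ and $\log_\pm z=(\log z)_\pm$. By (\ref{g}),
\begin{equation}\label{scal}
\theta^\beta g(z)\le g(\theta z)\le\theta^\alpha g(z)\quad(0\le\theta\le1),\qquad (1+\alpha)g\le\phi'\le(1+\beta)g .
\end{equation}
We set $\phi(z)=0$ for $z<0$.

Let $\F_{s,t}$ be the $\sigma$-algebra generated by $W$ on $(s,t)\times\R^d$, and let $p_t$ be the heat kernel. For $s<t$, let $Z_{s,t}(x,y)$ be the value at $(t,x)$ of the solution to the linear equation ($\phi=0$) started from $\delta_y$ at time $s$. Put
\[
H_{s,t}(x,y)=\frac{Z_{s,t}(x,y)}{p_{t-s}(x-y)},\qquad Z_{s,t}f(x)=\int Z_{s,t}(x,y)f(y)\,dy,\qquad Z_{s,s}f=f.
\]
We use a version with the following known properties.
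\begin{itemize}
\item[(Z1)] $Z$ is jointly continuous and strictly positive. The kernel $Z_{s,t}$ is $\F_{s,t}$-measurable, $\E[H_{s,t}(x,y)]=e^{a(t-s)}$, and $Z_{s,t}=Z_{r,t}Z_{s,r}$ for all $s\le r\le t$.
\item[(Z2)] The law of the field $H$ is invariant under translations of time and space. The fields $H_{-t,-s}(y,x)$ and $H_{s,t}(x+vt,y+vs)$, for any $v\in\R^d$, have the same law as $H_{s,t}(x,y)$.
\item[(Z3)] There is $k\ge0$ such that, for every bounded interval $I$,
\[
K_I:=\sup_{s<t\text{ in }I}\ \sup_{x,y}\frac{H_{s,t}(x,y)+H_{s,t}(x,y)^{-1}}{(1+|x|+|y|)^k}
\]
has finite moments of all orders.
\end{itemize}
For case (W) see Alberts et al.\ (2022). There (Z3) is obtained by summing their moment bounds for the suprema of $H^{\pm1}$ over dyadic boxes. In case (S) these are standard consequences of the Feynman--Kac formula, which writes $H$ as the average of a lognormal weight over a Brownian bridge. Jensen's inequality bounds the moments of $H^{\pm1}$, and Kolmogorov's criterion gives the continuity and the suprema. By (Z2), the law of $H_{s,t}(x,y)$ depends only on $t-s$.

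Let $\mathscr P$ be the set of Borel functions on $\R^d$ of at most polynomial growth, and $\mathscr P_+$ the subset of nonnegative ones. A Borel function of $(t,x)$ is called \textit{tempered} if it is bounded by a polynomial in $x$ on each bounded time interval. By (Z3), $Z_{s,t}f(x)$ is tempered for $f\in\mathscr P$.

By (Z1), (Z3) and Kolmogorov's theorems, there is a finite measure $\Pi^x_{s,t}$ on continuous paths $\omega:[s,t]\to\R^d$ with $\omega_t=x$ whose density at the times $t>t_1>\dots>t_n=s$ is
\[
Z_{t_1,t}(x,x_1)Z_{t_2,t_1}(x_1,x_2)\cdots Z_{t_n,t_{n-1}}(x_{n-1},x_n).
\]
This is the unnormalized polymer measure; see Alberts et al.\ (2014). For tempered $V\ge0$ let
\[
Z^V_{s,t}f(x)=\int\exp\Big\{-\int_s^tV(r,\omega_r)\,dr\Big\}f(\omega_s)\,\Pi^x_{s,t}(d\omega).
\]
The next lemma is the classical formula of Kac.

\begin{lemma}\label{kac}
Let $f\in\mathscr P$, and let $z$, $b$ and $V\ge0$ be tempered. If
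\[
z(t)=Z_{s,t}f-\int_s^tZ_{r,t}[V(r)z(r)-b(r)]\,dr,\qquad s\le t\le T,
\]
then $z(t)=Z^V_{s,t}f+\int_s^tZ^V_{r,t}b(r)\,dr$ for $s\le t\le T$.
\end{lemma}

\begin{proof}
Along each path we have $\int_r^tV(q)e^{-\int_q^tV}dq=1-e^{-\int_r^tV}$. By the product form of $\Pi^x_{r,t}$,
\[
\int_r^tZ^V_{q,t}[V(q)Z_{r,q}\psi]\,dq=(Z_{r,t}-Z^V_{r,t})\psi,\qquad\psi\in\mathscr P.
\]
Multiply the equation at time $q$ by $V(q)$, apply $Z^V_{q,t}$ and integrate in $q$. All integrals converge absolutely, and we get
\[
\int_s^tZ^V_{q,t}[Vz](q)\,dq=(Z_{s,t}-Z^V_{s,t})f-\int_s^t(Z_{r,t}-Z^V_{r,t})[Vz-b](r)\,dr.
\]
The left side also appears on the right. Cancelling it gives the result.
\end{proof}

\begin{proposition}\label{flow}
For $s\in\R$ and $f\in\mathscr P_+$ there is a unique tempered solution $u(t)=\Phi_{s,t}f$ to
\begin{equation}\label{int}
u(t)=Z_{s,t}f-\int_s^tZ_{r,t}\phi(u(r))\,dr,\qquad t\ge s.
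\end{equation}
It is $\F_{s,t}$-measurable, is continuous in $x$ for $t>s$, and satisfies
\begin{equation}\label{fk}
0\le\Phi_{s,t}f=Z^{g(u)}_{s,t}f\le Z_{s,t}f .
\end{equation}
We have $\Phi_{s,t}=\Phi_{r,t}\circ\Phi_{s,r}$ for $s\le r\le t$. If $v(t)=\Phi_{s,t}f'$ with $f'\in\mathscr P_+$, then
\begin{equation}\label{diff}
u(t)-v(t)=Z^V_{s,t}(f-f'),\qquad V=\frac{\phi(u)-\phi(v)}{u-v},
\end{equation}
where $V=\phi'(u)$ on $\{u=v\}$.
\end{proposition}

\begin{proof}
First replace $\phi$ by $\phi_n(z)=\phi(z\wedge n)$, which has a finite Lipschitz constant $L$. By (Z1), the $j$th difference in the Picard iteration is bounded by $L^j(t-s)^jZ_{s,t}f/j!$. Hence there is a tempered solution $u_n$. Lemma~\ref{kac} with $V=1_{\{u_n>0\}}\phi_n(u_n)/u_n$ shows $0\le u_n(t)\le Z_{s,t}f$. Apply the lemma to $u_n-u_{n+1}$, with $V$ the difference quotient of $\phi_n$ and $b=(\phi_{n+1}-\phi_n)(u_{n+1})\ge0$. It gives $u_n\ge u_{n+1}$. The limit solves (\ref{int}) by dominated convergence.

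Lemma~\ref{kac} yields (\ref{fk}) and (\ref{diff}) for arbitrary tempered solutions. This proves the uniqueness and hence the semigroup property. Finally, the integral over $[s,t-\varepsilon]$ in (\ref{int}) is continuous in $x$, and the remainder is $O(\varepsilon)$ locally uniformly.
\end{proof}

It follows that $\Phi_{s,t}$ preserves order and
\begin{equation}\label{lip}
|\Phi_{s,t}f-\Phi_{s,t}f'|\le Z_{s,t}|f-f'|.
\end{equation}
For $t>s$ the function $\Phi_{s,t}f$ is strictly positive unless $f=0$ a.e. Up to time reversal, (\ref{int}) is the spatial form of equation (2.9) in He, Li and Xu (2016). We keep their name \textit{random cumulant semigroup} even when $\phi$ is not a branching mechanism.

For a constant $m>0$, write $Z^{[m]}_{s,t}$ for $Z^V_{s,t}$ with $V(r)=g(\Phi_{s,r}m)$. This is a linear $\F_{s,t}$-measurable kernel, and $mZ^{[m]}_{s,t}1=\Phi_{s,t}m$. Let
\[
N_{s,t}f=\int_s^tZ_{r,t}\phi(Z_{s,r}f)\,dr.
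\]
We write $\Phi^a$ when the value of $a$ has to be shown.

\begin{corollary}
For $f\in\mathscr P_+$ and $s<t$ we have
\begin{gather}
Z^{[m]}_{s,t}(f\wedge m)\le\Phi_{s,t}f\le Z^{[m]}_{s,t}(f+m),\qquad m>0,\label{c1}\\
\Phi_{s,t}(mf)\ge mZ_{s,t}f-m^{1+\alpha}N_{s,t}f,\qquad 0<m\le1,\label{c2}\\
\Phi^{a+\kappa}_{s,t}f\ge\Phi^{a+\kappa}_{s,t}(e^{-\kappa(t-s)}f)\ge\Phi^a_{s,t}f,\qquad\kappa\ge0.\label{c3}
\end{gather}
\end{corollary}

\begin{proof}
The solutions started from $f\wedge m$ and $f+m$ lie below and above $\Phi_{s,r}m$, respectively. Since $g$ is increasing, (\ref{fk}) gives (\ref{c1}). Inequality (\ref{c2}) follows from (\ref{int}), (\ref{fk}) and (\ref{scal}).

For (\ref{c3}), let $u(r)=\Phi^a_{s,r}f$ and $v(r)=e^{\kappa(r-t)}u(r)$ on $[s,t]$. Then $v$ satisfies (\ref{int}) for the parameter $a+\kappa$, with $\phi(v)$ replaced by the larger function $vg(u)$. Apply Lemma~\ref{kac} to $\Phi^{a+\kappa}_{s,r}v(s)-v(r)$ with $b=vg(u)-\phi(v)\ge0$.
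\end{proof}

By a solution to (\ref{spde}) we mean a nonnegative predictable mild solution each of whose moments is a tempered function of $(t,x)$.

\begin{theorem}
For $f\in\mathscr P_+$, the field $\Phi_{0,t}f$ is the unique solution to (\ref{spde}) with initial value $f$, up to modification.
\end{theorem}

\begin{proof}
Let $b$ be predictable with tempered moments. For each $r$, the field $Z_{r,t}b(r)$, $t\ge r$, is the mild solution to the linear equation started from $b(r)$. By the stochastic Fubini theorem,
\[
z(t)=Z_{0,t}f-\int_0^tZ_{r,t}b(r)\,dr
\]
is a mild solution to $\partial_tz=\frac12\Delta z+az-b+\sigma z\xi$. It is the only one with tempered second moments, by the usual Gronwall argument; see Walsh (1986).

The moments of $\Phi_{0,t}f$ are tempered by (\ref{fk}). Taking $b(r)=\phi(\Phi_{0,r}f)$ shows that it solves (\ref{spde}). Conversely, let $u$ be a solution and take $b=\phi(u)$. Then $z$ is a modification of $u$. Almost surely, $0\le u(t,x)=z(t,x)\le Z_{0,t}f(x)$ for a.e.\ $(t,x)$. Thus $z$ is tempered and solves (\ref{int}).
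\end{proof}

For any Borel $f:\R^d\to[0,\infty]$ define $\Phi_{s,t}f=\lim_n\Phi_{s,t}(f\wedge n)$. By (\ref{lip}) this agrees with the former definition on $\mathscr P_+$. The \textit{maximal solution} is $U_{s,t}=\Phi_{s,t}(\infty)$. It decreases as $s$ decreases, and we set
\[
\bar u(t)=\lim_{s\to-\infty}U_{s,t}.
\]

\begin{proposition}\label{max}
There is a constant $M$ such that
\begin{equation}\label{mean}
\E[U_{0,t}(x)]\le M,\qquad\int_t^{t+1}\E[\phi(U_{0,r}(x))]\,dr\le C,\qquad t\ge1.
\end{equation}
Almost surely, $U_{s,t}\in\mathscr P_+$ for all $s<t$, and the semigroup property holds for all initial functions. The field $\bar u$ is stationary in time and space, $\bar u(t)$ is $\F_{-\infty,t}$-measurable, and $\bar u(t)=\Phi_{s,t}\bar u(s)$ for all $s<t$.
\end{proposition}

\begin{proof}
Let $u(t)=\Phi_{0,t}n$ and $m(t)=\E[u(t,x)]$, which does not depend on $x$. Since $Z_{r,t}$ is independent of $u(r)$,
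\[
m(t)=e^{at}n-\int_0^te^{a(t-r)}\E[\phi(u(r,0))]\,dr.
\]
By (\ref{scal}), $\phi(z)\ge g(1)(z^{1+\alpha}-1)$. Jensen's inequality gives $m'\le am+g(1)-g(1)m^{1+\alpha}$ a.e. Hence $m(t)\le C(1+t^{-1/\alpha})$ uniformly in $n$. This proves the first bound in (\ref{mean}). The second follows by taking expectations in (\ref{int}) over $[t,t+1]$ and letting $n\to\infty$.

Almost surely, $\int U_{q,r}(y)(1+|y|)^{-d-1}dy<\infty$ for all rational $q<r$. For $s<q<r<t$ we have $U_{s,t}\le Z_{r,t}U_{q,r}$, which belongs to $\mathscr P_+$ by (Z3). The remaining assertions follow from (\ref{lip}), dominated convergence and (Z2).
\end{proof}

Thus (\ref{spde}) defines a Markov process on the space $C_+$ of nonnegative continuous functions on $\R^d$, with the topology of locally uniform convergence. The unit mass $\delta_0$ at the zero function and the law $\bar\pi$ of $\bar u(0)$ are invariant for this process.

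\section{The Lyapunov exponent}

In this section we collect estimates for the linear equation. Let
\[
\mu_{s,t}(dy)=\frac{Z_{s,t}(0,y)\,dy}{Z_{s,t}1(0)},\qquad \ell_n=\E[\log Z_{-n,0}1(0)].
\]
The probability measure $\mu_{s,t}$ is independent of $\F_{-\infty,s}$. By (Z1) and Jensen's inequality with respect to $\mu_{-j,0}$,
\begin{equation}\label{super}
\E[\log Z_{-n-j,0}1(0)\,|\,\F_{-j,0}]\ge\log Z_{-j,0}1(0)+\ell_n .
\end{equation}
Hence $(\ell_n)$ is superadditive. Since $\ell_n\le an$, we can define the \textit{Lyapunov exponent}
\[
\lambda=\lim_{n\to\infty}\ell_n/n=\sup_{n\ge1}\ell_n/n .
\]
It has the form $\lambda=a-a_c$, where $a_c\ge0$ depends only on $d$, $\rho$ and $\sigma$. We write $\Phi^c$ for the semigroup with $a=a_c$ in the same environment. Put
\[
h_n=\log Z_{-n,0}1(0)-\lambda n,\qquad h_n'=\log Z_{-n,0}(0,0)-\lambda n,\qquad h_n^*=\max_{0\le j\le n}h_j,
\]
and
\[
D_n=\log(n+1)+\max_{1\le j\le n}\big(\|h_j\|_2+\|h_j'\|_2\big).
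\]
These quantities do not depend on $a$. Note that $h_0=0$ and $\E[h_n]\le0$.

The next proof uses two standard tools for directed polymers: martingale concentration, as in Comets et al.\ (2003) and Liu and Watbled (2009), and fractional moments, as in Comets and Vargas (2006). Let $Q=[-1/2,1/2)^d$.

\begin{proposition}\label{lyap}
We have $D_n=o(n)$ and $\|h_n^*\|_2\le3D_n$.
\end{proposition}

\begin{proof}
Let $L$ be the logarithm of $Z_{-n,0}1(0)$, $Z_{-n,0}1_Q(0)$ or $Z_{-n,0}(0,0)$. Write $Z_{-n,0}$ as the product of the kernels $Z_{-j,-j+1}$, and define $L_j$ by replacing the $j$th one by $p_1$. Then $e^{L-L_j}$ is an average of $H_{-j,-j+1}$ with respect to a probability measure determined by the other time slabs. By Jensen's inequality, the conditional mean of $e^{|L-L_j|}$ given those slabs is at most $C$.

Since $L_j$ does not involve the $j$th slab,
\[
\Delta_j:=\E[L|\F_{-j,0}]-\E[L|\F_{-j+1,0}]=\E[L-L_j|\F_{-j,0}]-\E[L-L_j|\F_{-j+1,0}].
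\]
Thus $\E[e^{|\Delta_j|}|\F_{-j+1,0}]\le C$. Using $e^{\theta x}\le1+\theta x+\theta^2e^{|x|}$ for $|\theta|\le1$, we obtain
\begin{equation}\label{conc}
\mathrm{Var}(L)\le Cn,\qquad\E[e^{\theta L}]\le\exp\{\theta\E[L]+C\theta^2n\}.
\end{equation}
As $\E[h_n]=o(n)$, the first assertion will follow from $\E[h_n']=o(n)$.

The conditional mean of $Z_{-n-1,0}(0,0)$ given $\F_{-n,0}$ is at most $e^aZ_{-n,0}1(0)$. Hence
\begin{equation}\label{pp}
\E[\exp\{h_{n+1}'-h_n\}]\le C,
\end{equation}
and so $\E[h'_{n+1}]\le C$.

For the other direction, note that $p_n(y+j)\le Ce^{-|j|^2/4n}p_n(y)$ for $y\in Q$ and $j\in\mathbb Z^d$. The field $H_{-n,0}(0,\cdot)$ is stationary by (Z2). For $\theta=n^{-1/2}$ we therefore have
\[
e^{\theta\ell_n}\le\sum_{j\in\mathbb Z^d}\E\big[(Z_{-n,0}1_{Q+j}(0))^\theta\big]\le C(n/\theta)^{d/2}\,\E\big[(Z_{-n,0}1_Q(0))^\theta\big].
\]
By (\ref{conc}), this gives $\E[\log Z_{-n,0}1_Q(0)]\ge\ell_n-C\sqrt n\log(n+1)$. Since
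\[
Z_{-n-1,0}(0,0)\ge Z_{-n,0}1_Q(0)\inf_{y\in Q}Z_{-n-1,-n}(y,0),
\]
we get $\E[h'_{n+1}]\ge-o(n)$.

Finally, (\ref{super}) shows $h_j\le\E[h_n|\F_{-j,0}]+D_n$ for $0\le j\le n$. Doob's inequality gives the second assertion.
\end{proof}

In case (W) we use two results on the KPZ equation, transferred to general $\sigma$ by scaling. By Amir et al.\ (2011),
\[
n^{-1/3}\big[\log Z_{-n,0}(0,0)-(a-\sigma^4/24)n\big]
\]
converges in law to a strictly positive multiple of a GUE Tracy--Widom variable, whose support is $\R$. By Corwin and Ghosal (2020a, 2020b), the absolute value of this random variable exceeds $x$ with probability at most $Ce^{-cx}$, uniformly in $n\ge1$. The same bound holds with $Z_{-n,0}1(0)$ in place of $Z_{-n,0}(0,0)$.

\begin{proposition}\label{white}
In case (W) we have $a_c=\sigma^4/24$ and $D_n\le Cn^{1/3}$. There is $c_0>0$ such that, for all large $n$,
\[
\E[(h_n)_-]\ge\E[(h_n)_+]\ge c_0n^{1/3}.
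\]
\end{proposition}

\begin{proof}
The limit theorem and Proposition~\ref{lyap} identify $a_c$. The tail estimates then bound $D_n$. By the limit theorem and Fatou's lemma, $\E[(h'_{n+1})_+]\ge cn^{1/3}$ for large $n$. By (\ref{pp}), $\E[(h'_{n+1}-h_n)_+]\le C$. This gives the lower bound for $\E[(h_n)_+]$. The other inequality is $\E[h_n]\le0$.
\end{proof}

\section{Extinction in the critical and subcritical cases}

We first show that the logarithm of a critical solution cannot fall much faster than that of the linear one.

\begin{lemma}\label{depth}
For every integer $T\ge1$ we have $\|\log_-\Phi^c_{0,T}1(0)\|_2\le CD_{T+1}$.
\end{lemma}

\begin{proof}
Take $a=a_c$. Let $w_r(y)=Z_{-1,r}(y,0)$, so that $w_r=Z_{0,r}w_0$ for $r\ge0$. Let $S=1\vee\sup_yw_0(y)\le CK_{[-1,0]}$ and $N=N_{0,T}w_0(0)$. Apply (\ref{c2}) to $w_0$ with
\[
m=S^{-1}\wedge(w_T(0)/2N)^{1/\alpha}.
\]
Since $mw_0\le1$, we get $\Phi^c_{0,T}1(0)\ge mw_T(0)/2$. Hence
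\[
\log_-\Phi^c_{0,T}1(0)\le C\big(1+\log S+|\log w_T(0)|+\log_+N\big).
\]
Here $\log w_T(0)$ has the law of $h'_{T+1}$. It remains to estimate $\log_+N$.

Write $N=\sum_{j=0}^{T-1}N_j$, where $N_j=\int_j^{j+1}Z_{r,T}\phi(w_r)(0)\,dr$. Let $m_j=\int w_{j-1}(y)dy$ for $j\ge1$ and $m_0=1$. For $j\le r\le j+1$, the $L^{1+\beta}$-norm of $Z_{j-1,r}(y,z)$ is bounded uniformly in $y$ and $z$. Also $\phi(z)\le C(1+z^{1+\beta})$. By Minkowski's inequality,
\[
\E[\phi(w_r(y))\,|\,\F_{-\infty,j-1}]\le C(1+m_j)^{1+\beta}.
\]
Now $Z_{r,T}=Z_{j+1,T}Z_{r,j+1}$, and $Z_{r,j+1}$ is independent of $w_r$. So the conditional mean of $N_j$ given the noise outside $[j-1,j+1]$ is at most $CB_j$, where
\[
B_j=(1+m_j)^{1+\beta}Z_{j+1,T}1(0).
\]
Therefore $N\le\Gamma\max_jB_j$, where $\Gamma=\sum_jN_j/B_j$ satisfies $\E[\Gamma]\le CT$. This implies $\|\log_+\Gamma\|_2\le C\log(T+1)$. By (Z2), both $\max_j\log m_j$ and $\max_j\log Z_{j+1,T}1(0)$ have the law of $h^*_{T-1}$. The result follows from Proposition~\ref{lyap}.
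\end{proof}

The next theorem is the main estimate of this section. In its proof, the linear propagator over $[r,T]$ is independent of the solution at time $r$. It therefore cannot select the places where the absorption is small.

\begin{theorem}\label{diss}
Suppose that $\lambda\ge0$. For every integer $T\ge2$,
\begin{equation}\label{main}
\E[g(U_{0,T}(0))]\le\lambda+CD_{T+1}/T.
\end{equation}
In particular, $\E[g(\bar u(0,0))]\le\lambda$.
\end{theorem}

\begin{proof}
Let $u(r)=U_{0,r}$ and $X(r)=Z_{r,T}u(r)(0)$ for $1\le r\le T$. By (\ref{int}) with initial time $r$,
\begin{equation}\label{X}
X(r)=u(T,0)+\int_r^TZ_{q,T}\phi(u(q))(0)\,dq.
\end{equation}
Thus $X$ is strictly positive and absolutely continuous. For a.e.\ $r$,
\[
-\frac{d}{dr}\log X(r)=\frac{\int u(r)g(u(r))\,d\mu_{r,T}}{\int u(r)\,d\mu_{r,T}}\ge\int g(u(r))\,d\mu_{r,T}.
\]
The last step is Chebyshev's association inequality, which applies because $g$ is increasing.

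The field $u(r)$ is stationary in space and independent of $\mu_{r,T}$. So the right side has mean $\E[g(U_{0,r}(0))]$. This is at least $\E[g(U_{0,T}(0))]$, because $U_{0,r}$ has the law of $U_{T-r,T}\ge U_{0,T}$. Integrating in $r$ gives
\[
(T-1)\E[g(U_{0,T}(0))]\le\E[\log X(1)]-\E[\log U_{0,T}(0)].
\]
Since $X(1)=Z_{1,T}1(0)\int u(1)\,d\mu_{1,T}$, Jensen's inequality and (\ref{mean}) yield
\[
\E[\log X(1)]\le\ell_{T-1}+\log M\le\lambda(T-1)+\log M.
\]
By (\ref{c3}) we have $U_{0,T}\ge\Phi^c_{0,T}1$. Then Lemma~\ref{depth} gives $-\E[\log U_{0,T}(0)]\le CD_{T+1}$, which proves (\ref{main}). The last assertion follows from $\bar u(T)\le U_{0,T}$ and $D_n=o(n)$.
\end{proof}

\begin{theorem}\label{ext}
Suppose that $\lambda\le0$. Then $\bar u=0$ a.s. For every compact $F\subset\R^d$,
\[
\sup_{f\in C_+}\sup_{x\in F}\Phi_{0,t}f(x)\to0\quad\text{in probability as }t\to\infty .
\]
The only invariant probability measure on $C_+$ is $\delta_0$.
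\end{theorem}

\begin{proof}
For $\lambda=0$, Theorem~\ref{diss} gives $\bar u(0,0)=0$ a.s. The same holds for $\lambda<0$ by (\ref{c3}). Then $\bar u=0$ by stationarity, continuity in space and the semigroup property. By Dini's theorem, $U_{-t,0}\downarrow0$ locally uniformly a.s. Since $\sup_f\Phi_{0,t}f=U_{0,t}$ has the law of $U_{-t,0}$, the other assertions follow.
\end{proof}

\section{Ergodicity in the supercritical case}

In this section we assume $\lambda>0$. We first find a lower bound for solutions started in the remote past. It comes from a reflected random walk, treated by the backward scheme of Loynes (1962).

\begin{lemma}\label{low}
There is $c_1=c_1(a)>0$ such that, for every nonzero $f\in C_+$, every sequence $s_n\to-\infty$ and every $(t,x)$, the variable
\[
u_*(t,x)=\liminf_{n\to\infty}\Phi_{s_n,t}f(x)
\]
is a.s.\ strictly positive and satisfies $\E[u_*(t,x)\wedge1]\ge c_1$.
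\end{lemma}

\begin{proof}
By translation and monotonicity, we may assume that $(t,x)=(0,0)$ and that $f$ has compact support. For $\psi=f$ or $\psi=1_Q$, set
\[
A=\inf_QZ_{s,r}\psi,\qquad\eta=\log(A/2),\qquad Y=\alpha^{-1}\log_+\big(2A^{-1}\sup_QN_{s,r}\psi\big).
\]
By (\ref{c2}) and monotonicity,
\begin{equation}\label{block}
\inf_Q\Phi_{s,r}(m\psi)\ge(m\wedge e^{-Y})e^{\eta},\qquad m>0.
\end{equation}
If $s$ and $r\ge s+1$ belong to a bounded interval $I$, then (Z3) gives $|\eta|+Y\le C'(1+\log K_I)$. Here $C'$ depends on $\psi$ and on the length of $I$.

For an integer $T\ge2$,
\[
\inf_QZ_{0,T}1_Q\ge\inf_{Q\times Q}Z_{T-1,T}\cdot\int_Q\int_QZ_{0,T-1}(y,z)\,dy\,dz.
\]
By Jensen's inequality and (Z2), the logarithm of the right side has mean at least $\lambda(T-1)+\E[h'_{T-1}]-C$. By Proposition~\ref{lyap}, we can fix $T$ so that this exceeds $\log2$.

Let $(\eta_j,Y_j)$ be the above variables for $\psi=1_Q$ and $[s,r]=[-jT,-(j-1)T]$. These pairs are i.i.d.\ and integrable, and $\E[\eta_1]>0$. Put $S_j=\eta_1+\dots+\eta_j$.

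Suppose that $-(n+2)T\le s\le-(n+1)T$, and let $x_j=\log\inf_Q\Phi_{s,-jT}f$ for $0\le j\le n$. By (\ref{block}), $x_{j-1}\ge\min(x_j,-Y_j)+\eta_j$. Hence
\[
x_0\ge(x_n+S_n)\wedge\zeta,\qquad\zeta:=\inf_{j\ge1}(S_j-Y_j).
\]
By (\ref{block}) with $\psi=f$ and $m=1$, we have $x_n\ge-R_n$, where $R_n=C'(1+\log K_{[-(n+2)T,-nT]})$. The variables $R_n$ are identically distributed and integrable. Thus a.s.\ $R_n/n\to0$, $Y_n/n\to0$ and $S_n/n\to\E[\eta_1]$. It follows that $u_*(0,0)\ge e^\zeta>0$ a.s. The variable $\zeta$ does not involve $f$ or $(s_n)$, so we can take $c_1=\E[e^\zeta\wedge1]$.
\end{proof}

Since $u_*\le\bar u$, the lemma shows that a.s.\ $\bar u(s)\ne0$ for all integers $s$. By (\ref{fk}), the field $\bar u$ is then a.s.\ strictly positive everywhere. It attracts larger solutions by its definition. We now deduce that it also attracts its smaller multiples.

\begin{lemma}\label{stab}
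Almost surely, $\Phi_{s,t}(\theta\bar u(s))(x)\to\bar u(t,x)$ as $s\to-\infty$, for all $(t,x)$ and $0<\theta<1$.
\end{lemma}

\begin{proof}
Let $v(r)=\Phi_{s,r}(\theta\bar u(s))$ and $w(r)=\Phi_{s,r}(2\bar u(s))$. By monotonicity and (\ref{fk}),
\[
\theta\bar u\le v\le\bar u\le w\le2\bar u.
\]
Put $b=(1+\beta)2^\beta-1$ and $\varepsilon=\theta(\alpha\wedge1)\le b$. By (\ref{scal}),
\[
\frac{\phi(w)-\phi(\bar u)}{w-\bar u}\le(1+b)g(\bar u).
\]
Using also $1-z^\alpha\ge(\alpha\wedge1)(1-z)$ for $0\le z\le1$, we get
\[
\frac{\phi(\bar u)-\phi(v)}{\bar u-v}=g(\bar u)+v\,\frac{g(\bar u)-g(v)}{\bar u-v}\ge(1+\varepsilon)g(\bar u).
\]
Let $J(\omega)=\int_s^tg(\bar u(r,\omega_r))dr$. By (\ref{fk}),
\[
P_s(d\omega)=\bar u(t,x)^{-1}e^{-J(\omega)}\bar u(s,\omega_s)\,\Pi^x_{s,t}(d\omega)
\]
is a probability measure. We apply (\ref{diff}) to the pairs $(\bar u,v)$ and $(w,\bar u)$. With Jensen's inequality this gives
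\[
1-\frac{v(t,x)}{\bar u(t,x)}\le\int e^{-\varepsilon J}dP_s\le\Big(\int e^{-bJ}dP_s\Big)^{\varepsilon/b}\le\Big(\frac{w(t,x)}{\bar u(t,x)}-1\Big)^{\varepsilon/b}.
\]
The right side tends to zero, because $w(t)\le U_{s,t}\downarrow\bar u(t)$.
\end{proof}

\begin{theorem}\label{erg}
Suppose that $\lambda>0$. For every nonzero $f\in C_+$ and every compact $F\subset\R^d$,
\[
\sup_{x\in F}|\Phi_{0,t}f(x)-\bar u(t,x)|\to0\quad\text{in probability as }t\to\infty.
\]
The invariant probability measures on $C_+$ are exactly $p\delta_0+(1-p)\bar\pi$, $0\le p\le1$.
\end{theorem}

\begin{proof}
Fix $s_n\to-\infty$ and define $u_*$ as in Lemma~\ref{low}. Then $u_*(t)\le\bar u(t)$, and $u_*(t)$ is $\F_{-\infty,t}$-measurable. By monotonicity and (\ref{lip}),
\begin{equation}\label{sup}
u_*(t)\ge\Phi_{s,t}u_*(s),\qquad s<t.
\end{equation}
Both $u_*(s)$ and $\bar u(s)$ are independent of $\F_{s,t}$. We apply (\ref{c1}) with $m=1$ and use the linearity of $Z^{[1]}_{s,t}$. By Lemma~\ref{low} and (\ref{mean}),
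\[
\E[u_*(t,x)|\F_{s,t}]\ge c_1\Phi_{s,t}1(x),\qquad\E[\bar u(t,x)|\F_{s,t}]\le(1+M)\Phi_{s,t}1(x).
\]
Let $s\to-\infty$ and put $\theta=c_1/(1+M)$. By martingale convergence, $u_*(t,x)\ge\theta\bar u(t,x)$ a.s.\ for each $(t,x)$. This step plays the role of the restart argument for particle systems.

By Fubini's theorem, a.s.\ $u_*(s)\ge\theta\bar u(s)$ a.e.\ for all integers $s$. Then (\ref{sup}) and Lemma~\ref{stab} give $u_*=\bar u$. Since $\Phi_{s_n,t}f\le U_{s_n,t}$, we conclude that a.s.\ $\Phi_{s_n,t}f\to\bar u(t)$ pointwise. By (\ref{lip}),
\[
|\Phi_{s_n,0}f-\bar u(0)|\le Z_{-1,0}|\Phi_{s_n,-1}f-\bar u(-1)|.
\]
For large $n$ the last integrand is bounded by $U_{-2,-1}$. By (Z3) and dominated convergence, the right side tends to zero uniformly on $F$. The pairs $(\Phi_{0,t}f,\bar u(t))$ and $(\Phi_{-t,0}f,\bar u(0))$ have the same law, and the sequence $(s_n)$ was arbitrary. This proves the first assertion.

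Consequently, the process with initial law $\pi$ converges in law to $\pi(\{0\})\delta_0+(1-\pi(\{0\}))\bar\pi$. An invariant $\pi$ must equal this limit.
\end{proof}

Combining Theorems~\ref{diss}, \ref{ext} and~\ref{erg} with Proposition~\ref{white}, we get the phase diagram for white noise.

\begin{corollary}
In case (W), let $a>0$ and $\sigma_c=(24a)^{1/4}$. If $\sigma\ge\sigma_c$, every solution converges in law to zero. If $\sigma<\sigma_c$, every nonzero solution converges in law to $\bar\pi$, and
\[
0<\E[g(\bar u(0,0))]\le(\sigma_c^4-\sigma^4)/24 .
\]
\end{corollary}

\section{Critical exponents}

In this section we consider case (W) with $0\le\lambda\le1$. The constants do not depend on $\lambda$ or $t$. Write $\tau=t\wedge\lambda^{-3/2}$, so that $\tau=t$ at the critical point.

\begin{theorem}\label{log}
There is $\tau_0$ such that
\[
c\tau^{1/3}\le-\E[\log U_{0,t}(0)]\le C\tau^{1/3}\qquad\text{whenever }\tau\ge\tau_0.
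\]
In particular, $c\lambda^{-1/2}\le-\E[\log\bar u(0,0)]\le C\lambda^{-1/2}$ for all small $\lambda>0$.
\end{theorem}

\begin{proof}
Since $\E[\log_+U_{0,t}(0)]\le M$, it suffices to estimate $\E[\log_-U_{0,t}(0)]$. As $t\to\infty$, this increases to $\E[\log_-\bar u(0,0)]$.

For the lower bound, let $n=\lfloor\varepsilon\tau\rfloor$ with $0<\varepsilon\le1/2$. We have
\[
U_{-t,0}(0)\le e^{h_n+\lambda n}\int U_{-t,-n}\,d\mu_{-n,0}.
\]
The integral has mean at most $M$, and $\lambda n\le\varepsilon\tau^{1/3}$. By Proposition~\ref{white}, for large $\tau$,
\[
\E[\log_-U_{0,t}(0)]\ge c_0(\varepsilon\tau/2)^{1/3}-\varepsilon\tau^{1/3}-M.
\]
It remains to choose $\varepsilon$ small and then $\tau_0$ large.

For the upper bound, (\ref{c3}) and Lemma~\ref{depth} with $T=\lceil t\rceil$ give $\E[\log_-U_{0,t}(0)]\le Ct^{1/3}$. We still have to show $\E[\log_-\bar u(0,0)]\le C\lambda^{-1/2}$ when $\lambda>0$. We adapt the second moment argument of Kingman (1962) for queues. Let $T=\lceil A\lambda^{-3/2}\rceil$, $m=e^{-\lambda T}$ and
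\[
\eta_n=\lambda T-\log_-\Phi^c_{nT,(n+1)T}1(0).
\]
By Lemma~\ref{depth}, we can fix the constant $A$ so that $\|\eta_n-\lambda T\|_2\le\lambda T/2$. Then $\E[\eta_n]\ge\lambda T/2$ and $\E[\eta_n^2]\le3(\lambda T)^2$.

By (\ref{c3}), the measure $Z^{[m]}_{nT,(n+1)T}(0,dy)$ has total mass $m^{-1}\Phi_{nT,(n+1)T}m(0)\ge e^{\eta_n}$. Let $\nu_n$ be its normalization, and let $X_n(y)=\log_+(m/\Phi_{0,nT}m(y))$. The field $X_n$ is stationary in space and independent of $(\eta_n,\nu_n)$, and $X_0=0$. By (\ref{c1}),
\[
\Phi_{0,(n+1)T}m(0)\ge me^{\eta_n}\int e^{-X_n}d\nu_n .
\]
Two applications of Jensen's inequality give $X_{n+1}(0)^2\le\int(X_n-\eta_n)^2d\nu_n$. Hence
\[
\E[X_{n+1}(0)^2]\le\E[X_n(0)^2]-\lambda T\,\E[X_n(0)]+3(\lambda T)^2.
\]
Summing over $n$ shows $\liminf_n\E[X_n(0)]\le3\lambda T$. Since $\log_-U_{0,nT}(0)\le\lambda T+X_n(0)$, we get $\E[\log_-\bar u(0,0)]\le4\lambda T\le C\lambda^{-1/2}$.
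\end{proof}

Although the logarithm of the density has such a large negative mean, the mean of $g(U_{0,t}(0))$ decays only as a power.

\begin{theorem}\label{dens}
Suppose that $g$ is convex. There is $\tau_1$ such that
\[
c\tau^{-4/3}\le\E[g(U_{0,t}(0))]\le C\tau^{-2/3}\qquad\text{whenever }\tau\ge\tau_1.
\]
In particular, $c\lambda^2\le\E[g(\bar u(0,0))]\le\lambda$ for all small $\lambda>0$.
\end{theorem}

\begin{proof}
The upper bounds follow from Theorem~\ref{diss} and Proposition~\ref{white}. The lower bound for $\bar u$ follows from that for $U_{0,t}$ by dominated convergence.

Let $T=\lceil A\tau\rceil$ with a constant $A\ge1$. Put $u(r)=U_{-T-t-1,r}$, and let $X(r)=Z_{r,0}u(r)(0)$ for $-T\le r\le0$. By Jensen's inequality,
\[
\log X(-T)\ge h_T+\int\log u(-T)\,d\mu_{-T,0}.
\]
Proposition~\ref{white} and the proof of Theorem~\ref{log} give $\E[\log_+X(-T)]\ge c_0T^{1/3}-C\tau^{1/3}$. We fix $A$ so that
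\begin{equation}\label{gain}
\E[\log_+X(-T)]\ge c_0T^{1/3}/2.
\end{equation}
Note that $\lambda T\le(2A)^{2/3}T^{1/3}$.

Let $R>0$ be a constant to be chosen. Define $\theta>0$ by $\theta^2T/2=((2A)^{2/3}+R)T^{1/3}$, and put $L=\theta T$. Then $L$ is a constant multiple of $T^{2/3}$, and $\theta\le1$ for large $\tau$. Let
\[
G(r)=\sup_{|y|\le L}g(u(r,y)),\qquad N=\int_{-T}^0Z_{r,0}\big[\phi(u(r))1_{\{|y|>L\}}\big](0)\,dr .
\]
As in (\ref{X}), we have $X(r)\le X(0)+N+\int_r^0G(q)X(q)dq$. By Gronwall's inequality,
\begin{equation}\label{gron}
\log_+X(-T)\le\int_{-T}^0G(r)\,dr+\log2+X(0)+\log_+N .
\end{equation}

We estimate $N$ as in Lemma~\ref{depth}. Let $e_\pm(y)=e^{\pm\theta y-\theta L}$, so that $1_{\{|y|>L\}}\le e_++e_-$. Let $N_j$ be the contribution of $[-j-1,-j]$ to $N$. By independence and (\ref{mean}),
\[
\E[N_j|\F_{-j,0}]\le CB_j,\qquad B_j=Z_{-j,0}(e_++e_-)(0).
\]
Hence $N\le\Gamma\max_{j<T}B_j$ with $\E[\Gamma]\le CT$. Completing the square in the heat kernel gives
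\[
Z_{-j,0}e_\pm(0)=e^{\theta^2j/2-\theta L}\int p_j(y)H_{-j,0}(0,y\pm\theta j)\,dy,\qquad j\ge1.
\]
By the shear invariance in (Z2), each of the two variables $\max_{j<T}\log Z_{-j,0}e_\pm(0)$ is stochastically smaller than
\[
h_T^*+\lambda T-\theta^2T/2\le h^*_T-RT^{1/3}.
\]
Since $(x-y)_+\le x^2/y$ for $y>0$, Propositions~\ref{lyap} and~\ref{white} yield
\[
\E[\log_+N]\le C\log T+CT^{1/3}/R,
\]
where $C$ does not depend on $R$. Choose $R$ and then $\tau_1$ large. From (\ref{gain}), (\ref{gron}) and $\E[X(0)]\le M$ we obtain
\begin{equation}\label{G}
\int_{-T}^0\E[G(r)]\,dr\ge c_0T^{1/3}/4.
\end{equation}

Finally, (\ref{fk}) and (Z3) give $\sup_Qu(r)\le CK_{[r-1,r]}\int p_2(y)u(r-1,y)dy$. By (\ref{scal}) and the convexity of $g$,
\[
\sup_Qg(u(r))\le CK_{[r-1,r]}^\beta\int p_2(y)g(u(r-1,y))\,dy.
\]
The two random factors are independent, and $u(r-1,y)$ is stochastically smaller than $U_{0,t}(0)$. Covering $[-L,L]$ by translates of $Q$, we get $\E[G(r)]\le CT^{2/3}\E[g(U_{0,t}(0))]$. Together with (\ref{G}), this proves the lower bound.
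\end{proof}

Simulations of related interface models by Kissinger et al.\ (2005) suggest a critical decay exponent close to $1.18$. This lies in the interval $[2/3,4/3]$ given by Theorem~\ref{dens}.

\section*{References}

\begin{list}{}{\leftmargin=2em\itemindent=-2em\itemsep=0pt}\small
\item Alberts, T., Janjigian, C., Rassoul-Agha, F. and Sepp\"al\"ainen, T. (2022): The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.
\item Alberts, T., Khanin, K. and Quastel, J. (2014): The continuum directed random polymer. \textit{J. Stat. Phys.} \textbf{154}.
\item Amir, G., Corwin, I. and Quastel, J. (2011): Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \textit{Comm. Pure Appl. Math.} \textbf{64}.
\item Chen, Z.-Q., Ren, Y.-X. and Zhao, G. (2026): Persistence and local extinction for superprocesses in random environments. arXiv:2604.20094.
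\item Comets, F., Shiga, T. and Yoshida, N. (2003): Directed polymers in a random environment: path localization and strong disorder. \textit{Bernoulli} \textbf{9}.
\item Comets, F. and Vargas, V. (2006): Majorizing multiplicative cascades for directed polymers in random media. \textit{ALEA} \textbf{2}.
\item Comets, F. and Yoshida, N. (2011): Branching random walks in space-time random environment: survival probability, global and local growth rates. \textit{J. Theoret. Probab.} \textbf{24}.
\item Corwin, I. and Ghosal, P. (2020a): Lower tail of the KPZ equation. \textit{Duke Math. J.} \textbf{169}.
\item Corwin, I. and Ghosal, P. (2020b): KPZ equation tails for general initial data. \textit{Electron. J. Probab.} \textbf{25}.
\item F\"oldes, J. and Stacy, D. (2026): Stochastic persistence in infinite dimensions. arXiv:2601.19145.
\item Garet, O. and Marchand, R. (2013): The critical branching random walk in a random environment dies out. \textit{Electron. Commun. Probab.} \textbf{18}.
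\item Grinstein, G., Mu\~noz, M.A. and Tu, Y. (1996): Phase structure of systems with multiplicative noise. \textit{Phys. Rev. Lett.} \textbf{76}.
\item He, H., Li, Z. and Xu, W. (2016): Continuous-state branching processes in L\'evy random environments. Preprint; published in \textit{J. Theoret. Probab.} \textbf{31} (2018).
\item Hong, J., Xiong, J. and Xu, W. (2026): A phase transition and critical persistence for superprocesses in random environments. arXiv:2611.36845.
\item Khoshnevisan, D., Kim, K., Mueller, C. and Shiu, S.-Y. (2023): Phase analysis for a family of stochastic reaction-diffusion equations. \textit{Electron. J. Probab.} \textbf{28}.
\item Kingman, J.F.C. (1962): Some inequalities for the queue GI/G/1. \textit{Biometrika} \textbf{49}.
\item Kissinger, T., Kotowicz, A., Kurz, O., Ginelli, F. and Hinrichsen, H. (2005): Nonequilibrium wetting of finite samples. \textit{J. Stat. Mech.}, P06002.
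\item Liu, Q. and Watbled, F. (2009): Exponential inequalities for martingales and asymptotic properties of the free energy of directed polymers in a random environment. \textit{Stochastic Process. Appl.} \textbf{119}.
\item Loynes, R.M. (1962): The stability of a queue with non-independent inter-arrival and service times. \textit{Proc. Cambridge Philos. Soc.} \textbf{58}.
\item Mytnik, L. (1996): Superprocesses in random environments. \textit{Ann. Probab.} \textbf{24}.
\item Mytnik, L. and Xiong, J. (2007): Local extinction for superprocesses in random environments. \textit{Electron. J. Probab.} \textbf{12}.
\item Tu, Y., Grinstein, G. and Mu\~noz, M.A. (1997): Systems with multiplicative noise: critical behavior from KPZ equation and numerics. \textit{Phys. Rev. Lett.} \textbf{78}.
\item Walsh, J.B. (1986): An introduction to stochastic partial differential equations. \textit{Lecture Notes in Math.} \textbf{1180}. Springer.
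\item Zimmermann, M.G., Toral, R., Piro, O. and San Miguel, M. (2000): Stochastic spatiotemporal intermittency and noise-induced transition to an absorbing phase. \textit{Phys. Rev. Lett.} \textbf{85}.
\end{list}

\end{document}
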